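\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}

\title[Attainment of the index]
	{Attainment of the index \\ for torsors under abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We show that a torsor under an abelian variety need not have
	a closed point whose degree is its index,
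	answering a question that goes back to Lang and Tate.
	This happens for a surface over $\Q$,
	and the failure is unbounded over every global field
	and every non-archimedean local field.
	Over a complete discrete valuation field with algebraically closed residue field,
	it can happen only if the abelian variety is wildly ramified.
\end{abstract}

\maketitle


\section{Introduction}
Let $A$ be an abelian variety over a field $K$ and let $X$ be a torsor under $A$.
The period $\per(X)$ is the order of the class of $X$ in $H^{1}(K, A)$.
The index $\ind(X)$ is the greatest common divisor
of the degrees of the closed points of $X$.
Lang and Tate (\cite{LT58}) introduced these invariants
in analogy with those of a Brauer class.
A Brauer class always has a splitting field whose degree equals its index.
Let us say that $X$ \emph{attains its index}
if it has a closed point of degree $\ind(X)$.
When $\dim A = 1$, every torsor attains its index by the Riemann-Roch theorem.
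The question whether this remains true in higher dimension
goes back to \cite{LT58} (see also \cite{Cla04}),
and to our knowledge it has been open.
The corresponding question for connected linear groups
was asked by Totaro (\cite{Tot04})
and answered negatively by Gordon-Sarney and Suresh (\cite{GS18}).

We show that the answer for abelian varieties is negative,
already over $\Q$ and in the smallest possible dimension.

\begin{Thm}
	\label{Thm:Surface}
	Let $C_{1}$, $C_{2}$ be the smooth projective curves of genus one over $\Q$ given by
		\[
			C_{1} \colon y^{2} = -7 (2 x^{4} - 2 x^{3} - 1),
			\qquad
			C_{2} \colon y^{2} = -7 (x^{4} - x^{2} + 1).
		\]
	Then $C_{1} \times C_{2}$ is a torsor under an abelian surface
	that has index $2$ and has no point over any quadratic field.
\end{Thm}

In general, the least degree of a closed point
is not even bounded in terms of the index and the base field.

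\begin{Thm}
	\label{Thm:Unbounded}
	Let $K$ be a field admitting a discrete valuation
	of residue characteristic $p > 0$, and let $N \ge 1$.
	Then there exists a torsor $X$ under an abelian variety over $K$
	such that $\per(X) = \ind(X) = p$
	and every closed point of $X$ has degree greater than $N$.
\end{Thm}

This applies to all non-archimedean local fields
and all infinite finitely generated fields.
For a number field, $p$ can be any prime.
The abelian varieties in the proof are wildly ramified.
When the residue field is algebraically closed, this cannot be avoided.

\begin{Thm}
	\label{Thm:Local}
	Let $K$ be a complete discrete valuation field
	with algebraically closed residue field of characteristic $p \ge 0$.
	\begin{enumerate}
		\item \label{Ass:Tame}
			If an abelian variety $A$ over $K$ acquires semistable reduction
			over a tame extension, then every torsor under $A$ attains its index.
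			In particular, this is so if $p = 0$ or $p > 2 \dim A + 1$.
		\item \label{Ass:Wild}
			If $p > 0$, then there exists a torsor
			under an abelian variety of dimension $\max(3, 2 p - 2)$ over $K$
			that has index $p$ and does not attain it.
	\end{enumerate}
\end{Thm}

The period in assertion (\ref{Ass:Tame}) may be divisible by $p$.
When $A$ has good reduction, the assertion follows from
Raynaud's regular model of a torsor (\cite[Proposition 8.1]{LLR04}),
and our proof adapts the homogeneity argument behind that model.
For $p > 0$, the theorem places the least dimension of a counterexample
between $(p - 1) / 2$ and $\max(3, 2 p - 2)$.
We do not determine its exact value.

Let us explain the mechanism in the simplest case,
which is assertion (\ref{Ass:Wild}) for $p = 2$.
The alternating group $A_{4}$ acts by affine maps on a three-dimensional torus
in such a way that every element has a fixed point but the whole group has none.
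The field $K$ has a Galois extension with group $A_{4}$,
so we can twist the cube of a Tate curve by this action.
Taking valuations of points, one sees that
an extension of $K$ splits the resulting torsor
exactly when its absolute Galois group has a fixed point on the torus.
The cyclic subgroups of $A_{4}$ give splitting fields of degrees $4$ and $6$.
There is none of degree $2$, since $A_{4}$ has no subgroup of index $2$.
The use of uniformization to study the index goes back to Gerritzen (\cite{Ger73}).

Section \ref{Sect:Surface} contains the proof of Theorem \ref{Thm:Surface}
and is independent of the rest.
In Section \ref{Sect:RedTorus}, we attach a torsor to an affine action on a torus.
In Section \ref{Sect:Wild}, we apply this to certain wild extensions
and obtain Theorems \ref{Thm:Unbounded} and \ref{Thm:Local} (\ref{Ass:Wild}).
Section \ref{Sect:RedP} reduces Theorem \ref{Thm:Local} (\ref{Ass:Tame})
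to a descent statement for torsors of $p$-power period,
which is proved in Section \ref{Sect:Descent}.

\begin{Notation}
	We write $K^{\sep}$ for a separable closure of a field $K$
	and $G_{K}$ for its absolute Galois group.
	If $K$ has a discrete valuation $v$,
	then $\Order_{K}$ is the valuation ring, $\pi$ is a prime element,
	$k$ is the residue field and $\hat{K}$ is the completion.
	We extend $v$ to algebraic extensions of $\hat{K}$.
	An extension $L / K$ splits a torsor $X$ if $X(L) \ne \emptyset$.
	We use two general facts.
	The period divides the index, and they have the same prime factors (\cite{LT58}).
	The index is also the greatest common divisor
	of the degrees of the finite separable splitting fields (\cite[Theorem 9.2]{GLL13}).
\end{Notation}


\section{A surface over $\Q$}
\label{Sect:Surface}
Let $\Q_{4}$ be the unramified quadratic extension of $\Q_{2}$.
Theorem \ref{Thm:Surface} follows from the next proposition.

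\begin{Prop}
	\label{Prop:Surface}
	Let $C_{1}$, $C_{2}$ be as in Theorem \ref{Thm:Surface}.
	\begin{enumerate}
		\item \label{Ass:Index}
			The index of $C_{1} \times C_{2}$ is $2$.
		\item \label{Ass:C1}
			The curve $C_{1}$ has no point over $\Q_{4}$.
		\item \label{Ass:C2}
			Every quadratic field over which $C_{2}$ has a point embeds into $\Q_{4}$.
	\end{enumerate}
\end{Prop}

\begin{proof}
	(\ref{Ass:Index}).
	Setting $x = 0$ on both curves gives a point
	over the quartic field $\Q(\sqrt{7}, \sqrt{-7})$.
	Let $\theta$ be a root of $\theta^{3} = \theta + 1$.
	Then $\theta^{5} = \theta^{2} + \theta + 1$
	and $\theta^{7} = 2 \theta^{2} + 2 \theta + 1$, and so
		\[
			2 \theta^{8} - 2 \theta^{6} - 1 = 2 \theta^{5} - 1 = \theta^{7},
			\qquad
			\theta^{4} - \theta^{2} + 1 = \theta^{3}.
		\]
	Hence $x = \theta^{2}$ on $C_{1}$ and $x = \theta$ on $C_{2}$
	give a point over the sextic field $\Q(\theta, \sqrt{-7 \theta})$.
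	Thus the index divides $2$.
	It is even because $C_{2}$ has no real point.

	(\ref{Ass:C1}).
	Note that $-7$ is a square in $\Q_{2}$.
	The points at infinity are not defined over $\Q_{4}$,
	since $2$ is not a square there.
	If $x \in \Q_{4}$ is not integral,
	then $2 x^{4} - 2 x^{3} - 1$ has odd valuation.
	If $x$ is integral, we write
		\[
			2 x^{4} - 2 x^{3} - 1 = 1 + 2 (x^{4} - x^{3} - 1).
		\]
	The polynomial $x^{4} + x^{3} + 1$ has no root in $\F_{4}$.
	Hence this element is congruent to $1$ modulo $2$ but not modulo $4$.
	Such an element is not a square in $\Q_{4}$.

	(\ref{Ass:C2}).
	The curve $C_{2}$ has four maps of degree $2$ to curves of genus zero.
	The first is $x \colon C_{2} \to \mathbb{P}^{1}$.
	The others, with their targets, are
		\begin{align*}
			(s, z) &= (x^{2}, y),
				& z^{2} &= -7 (s^{2} - s + 1), \\
			(s, z) &= (x - x^{-1}, y / x),
				& z^{2} &= -7 (s^{2} + 1), \\
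			(s, z) &= (x + x^{-1}, y / x),
				& z^{2} &= -7 (s^{2} - 3).
		\end{align*}
	The first two conics have no real point.
	The third has no point over $\Q_{7}$, since $3$ is not a square modulo $7$.

	The fibers of each of the four maps form a complete linear system of degree $2$.
	The covering involutions send $x$ to $x$, $-x$, $-x^{-1}$, $x^{-1}$, respectively.
	Hence we get four distinct rational points of $\Pic^{2}_{C_{2}}$.
	The Jacobian of a curve $y^{2} = a x^{4} + b x^{2} + c$
	is $w^{2} = u (u^{2} - 2 b u + b^{2} - 4 a c)$,
	so the Jacobian of $C_{2}$ is the curve $J$ of Lemma \ref{Lem:Descent} below.
	By that lemma, $\Pic^{2}_{C_{2}}$ has no other rational point.

	Now suppose that $C_{2}$ has a point over a quadratic field $F$.
	This point is not rational,
	so together with its conjugate it forms a divisor of degree $2$ over $\Q$.
	The divisor is a fiber of one of the four maps over a rational point,
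	hence a fiber of $x$.
	Therefore
		\[
			F = \Q \bigl( \sqrt{-7 (a^{4} - a^{2} b^{2} + b^{4})} \bigr)
		\]
	for some coprime integers $a$, $b$.
	The radicand is congruent to $1$ modulo $4$, so it is a square in $\Q_{4}$.
\end{proof}

\begin{Lem}
	\label{Lem:Descent}
	The elliptic curve $J \colon w^{2} = u (u + 7) (u - 21)$
	has exactly four rational points.
\end{Lem}

\begin{proof}
	The curve has good reduction at $5$, and $J(\F_{5})$ has order $4$.
	Hence the torsion subgroup of $J(\Q)$ is $J[2]$.
	We show that the rank is zero by a complete $2$-descent
	(\cite[Proposition X.1.4]{Sil09}).
	The functions $u$ and $u + 7$ induce an injection
		\[
			(d_{1}, d_{2}) \colon J(\Q) / 2 J(\Q) \to (\Q^{\times} / \Q^{\times 2})^{2},
		\]
	where $d_{1}$ is represented by a divisor of $21$ and $d_{2}$ by a divisor of $14$,
	of either sign.
	The points of order $2$ have images $(-3, 7)$, $(-7, 1)$ and $(21, 7)$.
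	These remain distinct and non-trivial over $\Q_{7}$,
	and $J(\Q_{7}) / 2 J(\Q_{7})$ has order $4$.
	Hence, after adding an element of $J[2]$ to a point $(u, w)$ of infinite order,
	we may assume that $d_{1}$ and $d_{2}$ are squares in $\Q_{7}$.
	This means that $d_{1} \in \{1, -3\}$ and $d_{2} \in \{1, 2\}$.
	It is enough to show that $d_{1} = d_{2} = 1$.

	Let $v$ be the $2$-adic valuation.
	The classes of $u$, $u + 7$, $u - 21$ modulo squares
	are $d_{1}$, $d_{2}$, $d_{1} d_{2}$, and $v(u)$ is even.
	If $v(u) > 0$, then $u + 7 \equiv 3 \pmod{4}$, which is impossible.
	If $v(u) < 0$, then $(u + 7) / u$ and $(u - 21) / u$ are units
	that are congruent modulo $8$.
	Hence $d_{2}$ is a unit and $d_{1}$ is a square in $\Q_{2}$,
	so $d_{1} = d_{2} = 1$.
	If $v(u) = 0$, then $u \equiv 1 \pmod{4}$,
	and we can write $u + 7 = 4 r$ and $u - 21 = 4 (r - 7)$ with $r \in \Z_{2}$.
	Exactly one of $r$ and $r - 7$ is a unit, and their product has even valuation.
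	Hence both have even valuation, so $d_{2} = 1$ and one of them is divisible by $4$.
	Since $r$ is a square, we cannot have $r \equiv 7 \pmod{4}$.
	Thus $4$ divides $r$, so $u \equiv 1 \pmod{8}$ and $d_{1} = 1$.
\end{proof}


\section{Reduction to affine actions on tori}
\label{Sect:RedTorus}
Let $G$ be a finite group.
By a \emph{$G$-torus} of rank $g$,
we mean a group $T = \Lambda \otimes \Q / \Z$,
where $\Lambda$ is a $G$-module that is free of rank $g$ over $\Z$,
together with an affine action $x \mapsto \sigma x + c_{\sigma}$ of $G$.
Here $c$ is a $1$-cocycle with values in $T$.
A subgroup $H$ has a fixed point for the affine action
if and only if the class of $c$ vanishes in $H^{1}(H, T)$.

Let $K$ be a field with a discrete valuation
and fix an embedding $K^{\sep} \subset \hat{K}^{\sep}$.
The next proposition turns the construction of torsors
into a problem about fixed points.

\begin{Prop}
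	\label{Prop:Torus}
	Let $M / K$ be a finite Galois extension with group $G$ and let $T$ be a $G$-torus.
	Then there exist an abelian variety $A$ over $K$ and a torsor $X$ under $A$
	with the following properties.
	\begin{enumerate}
		\item \label{Ass:Fixed}
			If a subgroup $H$ of $G$ has a fixed point on $T$, then $M^{H}$ splits $X$.
		\item \label{Ass:Split}
			If a finite extension $E$ of $\hat{K}$ splits $X$,
			then the image of $G_{E}$ in $G$ has a fixed point on $T$.
	\end{enumerate}
	If $K$ is complete, then we can take $A$ to be a form, split by $M$,
	of the $g$-th power of a Tate curve, where $g$ is the rank of $T$.
\end{Prop}

\begin{proof}
	Choose $n \ge 1$ such that $T[n]$ contains all the $c_{\sigma}$
	and contains a fixed point of every subgroup of $G$ that has one.
	Take $B$, $P$, $\tau$ as in Lemma \ref{Lem:Tate} below.
	Let $A = \Lambda \otimes B$ be the twist of $B^{g}$
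	with $A(K^{\sep}) = \Lambda \otimes B(K^{\sep})$ as a Galois module (\cite{MRS07}).
	The point $P$ gives an equivariant homomorphism
		\[
			T[n] \to A(K^{\sep}),
			\qquad
			\lambda \otimes (1 / n) \mapsto \lambda \otimes P.
		\]
	Let $X$ be the torsor defined by the image of $c$.
	If $H$ has a fixed point, then $c|_{H}$ is a coboundary in $T[n]$.
	This gives (\ref{Ass:Fixed}).

	Let $E$ be as in (\ref{Ass:Split}) and let $H$ be the image of $G_{E}$ in $G$.
	The $G_{E}$-equivariant homomorphism $1 \otimes \tau \colon A(E^{\sep}) \to T$
	sends the class of $X_{E}$ to the inflation of the class of $c|_{H}$.
	Inflation is injective on $H^{1}$.
	Hence $c|_{H}$ is a coboundary in $T$, which gives (\ref{Ass:Split}).
\end{proof}

\begin{Lem}
	\label{Lem:Tate}
	For every $n \ge 1$, there exist an abelian variety $B$ over $K$,
	a point $P \in B(K)$ with $n P = 0$,
	and a Galois invariant homomorphism $\tau$
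	from the group of points of $B$ over an algebraic closure of $\hat{K}$ to $\Q / \Z$
	such that $\tau(P) = 1 / n$.
	If $K$ is complete, then we can take $B$ to be a Tate curve.
\end{Lem}

\begin{proof}
	Let $t = \pi^{n r}$ with $r$ large
	and let $B_{0}$ be the elliptic curve $y^{2} + x y = x^{3} - t$ over $K$.
	It has split multiplicative reduction and $1 / j(B_{0}) = t - 432 t^{2}$.
	Hence over $\hat{K}$ it is a Tate curve,
	whose parameter $q$ is given by a series in $t + t^{2} \Z[[t]]$.
	This $q$ is an $n$-th power in $\hat{K}$.
	In characteristic zero, the reason is that $q / t$ is close to $1$.
	In characteristic $p$, write $n = p^{a} n'$ with $n'$ prime to $p$.
	Then $q / t \in 1 + t \F_{p}[[t]]$ is the $p^{a}$-th power of a principal unit,
	and a principal unit is an $n'$-th power.

	Let $P_{0} \in B_{0}(\hat{K}) = \hat{K}^{\times} / q^{\Z}$
	be the class of an $n$-th root of $q$.
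	The Galois invariant homomorphism $\tau_{0} \colon z \mapsto v(z) / v(q)$
	sends $P_{0}$ to $1 / n$.
	Being a torsion point, $P_{0}$ is defined
	over a finite extension $K' \subset \hat{K}$ of $K$.
	We can take $K' / K$ separable.
	Indeed, in characteristic $p$,
	the curve $B_{0}$ is the $p^{a}$-th Frobenius twist of an ordinary curve over $K$,
	so its $p^{a}$-torsion points lie in the \'etale kernel of the iterated Verschiebung.

	Let $B = \Res_{K' / K} (B_{0})_{K'}$
	and let $P$ correspond to $P_{0}$ under $B(K) = B_{0}(K')$.
	The inclusion $K' \subset \hat{K}$ defines
	a projection $B_{\hat{K}} \to (B_{0})_{\hat{K}}$ that sends $P$ to $P_{0}$.
	We take $\tau$ to be its composite with $\tau_{0}$.
	If $K$ is complete, then $K' = K$ and $B = B_{0}$.
\end{proof}


\section{Torsors from wild extensions}
\label{Sect:Wild}
In this section, $K$ has a discrete valuation of residue characteristic $p > 0$.
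We use Artin-Schreier equations in any characteristic, as in \cite{MW56}.
Let $q$ be a power of $p$ with $\F_{q} \subset k$,
let $m \ge 1$ be prime to $p$, and consider
	\[
		f_{q, m}(x) = \pi (x^{q} - x)^{m} - 1.
	\]
Its reciprocal polynomial is Eisenstein up to sign, and its derivative is non-zero.
Let $\alpha$ be a root and set $\varpi = (\alpha^{q} - \alpha)^{-1}$,
so that $\varpi^{m} = \pi$.
Then $\hat{K}(\alpha) / \hat{K}$ is separable and totally ramified of degree $q m$,
with prime element $\alpha^{-1}$.
Since $v(p \alpha^{q - 1}) > 0$,
the polynomial $(\alpha + y)^{q} - (\alpha + y) - \varpi^{-1}$ in $y$
has integral coefficients and reduces to $y^{q} - y$.
By Hensel's lemma, $\hat{K}(\alpha) / \hat{K}(\varpi)$ is Galois,
and sending $\sigma$ to the residue of $\sigma \alpha - \alpha$ gives
	\begin{equation}
		\label{Eq:AS}
		\Gal(\hat{K}(\alpha) / \hat{K}(\varpi)) \cong \F_{q}.
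	\end{equation}
If $m$ divides $q - 1$, then $\omega \alpha$ is also a root for every $\omega \in \mu_{m}$.
In that case $\hat{K}(\alpha) / \hat{K}$ is Galois with group $\F_{q} \rtimes \mu_{m}$.

\begin{proof}[Proof of Theorem \ref{Thm:Unbounded}]
	Take distinct primes $\ell_{1}, \ell_{2} > \max(N, p)$.
	Let $\Omega$ be the set of roots of $f_{p, \ell_{1}} f_{p, \ell_{2}}$,
	let $M = K(\Omega)$ and let $G = \Gal(M / K)$.
	Let $I$ be the kernel of the degree map $\Z[\Omega] \to \Z$
	and let $\Lambda$ be the kernel of a surjection
	from a finitely generated free $\Z[G]$-module onto $I$.
	For every subgroup $H$ of $G$, we have isomorphisms
		\[
			H^{1}(H, I) \cong H^{2}(H, \Lambda) \cong H^{1}(H, \Lambda \otimes \Q / \Z)
		\]
	compatible with restriction.
	The image of $1 \in \Z$ in $H^{1}(G, I)$ therefore defines a $G$-torus $T$.
	A subgroup $H$ has a fixed point on $T$
	if and only if $\Z[\Omega]^{H} \to \Z$ is surjective,
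	that is, if and only if the lengths of the $H$-orbits in $\Omega$
	have greatest common divisor $1$.

	Let $X$ be the torsor given by Proposition \ref{Prop:Torus}.
	It is split by $K(\alpha)$ for every $\alpha \in \Omega$.
	These fields have degrees $p \ell_{1}$ and $p \ell_{2}$, so $\ind(X)$ divides $p$.
	Suppose that $X$ has a closed point of degree at most $N$.
	Then $X$ is split by an extension $E / \hat{K}$ of degree at most $N$.
	By Lemma \ref{Lem:Disjoint} below,
	every orbit of $G_{E}$ in $\Omega$ has length divisible by $p$.
	This contradicts Proposition \ref{Prop:Torus} (\ref{Ass:Split}).
	In particular $X$ is non-trivial, so $\per(X) = \ind(X) = p$.
\end{proof}

\begin{Lem}
	\label{Lem:Disjoint}
	Let $\ell \ne p$ be a prime, let $\alpha$ be a root of $f_{p, \ell}$
	and let $E / \hat{K}$ be an extension of degree less than $\ell$.
	Then $p$ divides $[E(\alpha) : E]$.
\end{Lem}

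\begin{proof}
	Since $\alpha$ is separable, we may assume that $E / \hat{K}$ is separable.
	Suppose that $p$ does not divide $[E(\alpha) : E]$.
	Then $\alpha \in E(\varpi)$ by \eqref{Eq:AS}.
	Let $K_{0} = \hat{K}(\mu_{\ell})$, which is unramified over $\hat{K}$,
	and let $E_{0}$ be the Galois closure of $E K_{0}$ over $K_{0}$.
	The degree of $E_{0} / K_{0}$ is prime to $\ell$, so
		\[
			\Gal(E_{0}(\varpi) / K_{0}) = \Gal(E_{0} / K_{0}) \times \mu_{\ell}.
		\]
	Hence $K_{0}(\alpha) = F(\varpi)$
	for a cyclic extension $F / K_{0}$ of degree $p$.
	The extension $K_{0}(\alpha) / F$ is totally ramified of degree $\ell$.

	Let $\beta = \alpha^{-1}$
	and let $\sigma \in \Gal(K_{0}(\alpha) / K_{0}(\varpi))$
	correspond to $1$ under \eqref{Eq:AS}.
	We have $\sigma \beta / \beta \equiv 1 - \beta$ modulo $\beta^{2}$.
	Since the ring of integers of $K_{0}(\alpha)$ is $\Order_{K_{0}}[\beta]$,
	we have $\sigma u / u \equiv 1$ modulo $\beta^{2}$ for every unit $u$.
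	A prime element $\pi_{F}$ of $F$ is a unit times $\beta^{\ell}$.
	Hence
		\[
			\sigma \pi_{F} / \pi_{F} - 1 \equiv - \ell \beta \pmod{\beta^{2}}.
		\]
	The left-hand side is thus a prime element of $K_{0}(\alpha)$ that lies in $F$,
	a contradiction.
\end{proof}

To obtain examples of small dimension, we write down tori directly.
Set $\Gamma_{2} = A_{4}$.
For an odd prime $p$, let $\Gamma_{p}$ be the product of $\Z / p \Z$
and the dihedral group of order $2 p$.

\begin{Prop}
	\label{Prop:Small}
	For every prime $p$, there exists a $\Gamma_{p}$-torus of rank $\max(3, 2 p - 2)$
	on which two subgroups whose indices have greatest common divisor $p$
	each have a fixed point,
	while no subgroup of index $1$ or $p$ has a fixed point.
\end{Prop}

\begin{proof}
	First let $p = 2$.
	Take $\Lambda = \Z^{3} + \Z (\frac{1}{2}, \frac{1}{2}, \frac{1}{2})$
	and $T = \Q^{3} / \Lambda$.
	Consider the affine maps $r(x, y, z) = (z, x, y)$ and
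		\begin{gather*}
			a(x, y, z) = (-x, \tfrac{1}{2} - y, z),
			\qquad
			b(x, y, z) = (x, -y, \tfrac{1}{2} - z), \\
			c(x, y, z) = (\tfrac{1}{2} - x, y, -z).
		\end{gather*}
	The maps $a$, $b$, $c$ are involutions, they satisfy $a b = c$ on $T$,
	and conjugation by $r$ permutes them cyclically.
	Hence we get an action of $A_{4}$.
	The map $r$ fixes $0$ and the map $a$ fixes $(0, \frac{1}{4}, 0)$.
	They generate subgroups of index $4$ and $6$, respectively.
	A fixed point of $a$ satisfies $2 y \in \frac{1}{2} + \Z$,
	and a fixed point of $b$ satisfies $2 y \in \Z$.
	Thus $A_{4}$ has no fixed point, and it has no subgroup of index $2$.

	Next let $p$ be odd.
	Write $\Gamma_{p} = \langle a \rangle \times (\langle b \rangle \rtimes \langle s \rangle)$,
	where $a$ and $b$ have order $p$ and the involution $s$ inverts $b$.
	Let $\zeta$ be a primitive $p$-th root of unity,
	$T = (\Q(\zeta) / \Z[\zeta])^{2}$ and $t = (1 - \zeta)^{-1}$.
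	Modulo $\Z[\zeta]$, the element $t$ has order $p$
	and satisfies $\zeta t \equiv t \equiv - \bar{t}$.
	Hence
		\[
			a(x, y) = (\zeta x, y + t),
			\quad
			b(x, y) = (x + t, \zeta y),
			\quad
			s(x, y) = (-x, - \bar{y})
		\]
	define an action of $\Gamma_{p}$.
	The element $s$ fixes $0$ and the element $a b$ fixes $(t^{2}, t^{2})$.
	They generate subgroups of index $p^{2}$ and $2 p$, respectively.
	Let $H$ be a subgroup of index $1$ or $p$.
	Then $H \cap \langle a, b \rangle$ is non-trivial
	and stable under $a^{i} b^{j} \mapsto a^{i} b^{-j}$.
	Hence $H$ contains $a$ or $b$, and neither of these has a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Local} (\ref{Ass:Wild})]
	The field $K$ has a Galois extension with group $\Gamma_{p}$.
	For $p = 2$, take the splitting field of $f_{4, 3}$.
	For odd $p$, take the composite of the splitting fields of $f_{p, 1}$ and $f_{p, 2}$,
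	whose Galois groups have no common non-trivial quotient.
	Apply Proposition \ref{Prop:Torus} to the torus of Proposition \ref{Prop:Small}.
	The resulting torsor has index dividing $p$.
	If $E / K$ has degree $1$ or $p$,
	then the image of $G_{E}$ in $\Gamma_{p}$ has index $1$ or $p$,
	so $E$ does not split the torsor.
	Hence the index is $p$ and is not attained.
\end{proof}


\section{Reduction to torsors of $p$-power period}
\label{Sect:RedP}
From now on, $K$ is complete with algebraically closed residue field $k$
of characteristic $p \ge 0$.
For an integer $m \ge 1$ invertible in $k$,
the field $K_{m} = K(\pi^{1 / m})$ is the unique extension of $K$ of degree $m$.
It is contained in every finite extension whose degree is divisible by $m$.
We deduce Theorem \ref{Thm:Local} (\ref{Ass:Tame}) from the following statement.

\begin{Prop}
	\label{Prop:Descent}
	Assume $p > 0$.
	Let $K' / K$ be a finite tame extension,
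	let $A$ be an abelian variety over $K$ with semistable reduction over $K'$
	and let $X$ be a torsor under $A$ of $p$-power period.
	Suppose that $X$ is split by a separable extension $L / K'$
	whose degree $d$ is a power of $p$.
	Then $X$ has a closed point whose degree over $K$ divides $d$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{Thm:Local} (\ref{Ass:Tame})]
	Write the class of a torsor $X$ as the sum of its primary components $X_{\ell}$.
	A field splits $X$ if and only if it splits every $X_{\ell}$.
	The index of $X_{\ell}$ is a power of $\ell$ dividing $\ind(X)$.
	If every $X_{\ell}$ attains its index,
	then a composite of the corresponding fields splits $X$
	and has degree $\prod_{\ell} \ind(X_{\ell})$.
	This degree divides $\ind(X)$, so it equals $\ind(X)$.
	Hence we may assume that $\ind(X) = \ell^{a}$ for a prime $\ell$.

	Take a separable splitting field $L$ of degree $\ell^{a} m$ with $m$ prime to $\ell$.
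	If $\ell \ne p$, then $L$ contains $K_{\ell^{a}}$.
	The period of $X$ over $K_{\ell^{a}}$ divides both $m$ and $\ell^{a}$,
	so $K_{\ell^{a}}$ splits $X$.
	If $\ell = p$, then $L$ contains $K_{m}$.
	Take a finite tame extension $K'$ of $K_{m}$
	over which $A$ has semistable reduction,
	and apply Proposition \ref{Prop:Descent} to $L K' / K'$, which has degree $p^{a}$.

	For the last sentence of the assertion, let $\ell \ne p$ be an odd prime.
	The characteristic polynomials of the elements of $G_{K}$
	on the Tate module $T_{\ell} A$ have integer coefficients
	(\cite[Exp.\ IX, 4.3]{SGA7}).
	Hence no element can act with order $p > 2 \dim A + 1$.
	Thus $K(A[\ell]) / K$ is tame if $p = 0$ or $p > 2 \dim A + 1$,
	and $A$ has semistable reduction over this field (\cite[Exp.\ IX, 4.7]{SGA7}).
\end{proof}


\section{Descent along a tame extension}
\label{Sect:Descent}
We keep the notation of Proposition \ref{Prop:Descent}.
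We first recall what we need about semistable reduction;
see \cite[Exp.\ IX, 3.3 and 11.5]{SGA7} and \cite{BX96}.
Let $\cA$ be the identity component of the N\'eron model of $A_{K'}$.
It is smooth and quasi-projective over $\Order_{K'}$,
and its formation commutes with finite extensions of $K'$.
Set
	\[
		A^{0} = \cA(\Order_{K^{\sep}}),
		\qquad
		\Phi = A(K^{\sep}) / A^{0}.
	\]
Both are $G_{K}$-modules, and $G_{K'}$ acts trivially on $\Phi$.
For a finite separable extension $F / K'$,
let $\Phi_{F}$ be the image of $A(F)$ in $\Phi$.
There exist lattices $\Lambda \subset \Lambda'$ of the same rank
and an isomorphism $\Phi \cong (\Lambda' \otimes \Q) / \Lambda$
under which $\Phi_{F}$ corresponds to $[F : K']^{-1} \Lambda' / \Lambda$.
In particular, $\Phi$ is divisible and
	\begin{equat}\end{equat}
	\begin{equation}
		\label{Eq:Comp}
		\Phi_{L} = \{\phi \in \Phi \mid d \phi \in \Phi_{K'}\}.
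	\end{equation}

\begin{proof}[Proof of Proposition \ref{Prop:Descent}]
	Take $x \in X(L)$.
	The set $\Psi = X(K^{\sep}) / A^{0}$ is a torsor under $\Phi$
	with a compatible action of $G_{K}$.
	We write $[y]$ for the class of a point $y$ modulo $A^{0}$.

	First we reduce to the case where $G_{K'}$ acts trivially on $\Psi$.
	This group acts by translations.
	The kernel of its action is normal in $G_{K}$,
	and it contains $G_{L}$ because $G_{L}$ fixes $[x]$.
	Hence the kernel is $G_{L_{0}}$
	for a Galois extension $L_{0} / K$ with $K' \subset L_{0} \subset L$.
	The normal $p$-subgroup $\Gal(L_{0} / K')$ of $\Gal(L_{0} / K)$
	has index prime to $p$, so it has a complement.
	Let $K_{1}$ be the fixed field of a complement.
	Then $L_{0} / K_{1}$ is tame and $[K_{1} : K] [L : L_{0}] = d$.
	Thus it suffices to prove the proposition
	for $K_{1} \subset L_{0} \subset L$ in place of $K \subset K' \subset L$.
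	We may therefore assume that $G_{K}$ acts on $\Psi$ through $C = \Gal(K' / K)$.

	Next we adjust the point $x$.
	Let $X^{(d)}$ be the $d$-fold contracted product of $X$,
	whose class is $d$ times that of $X$.
	Sums of $d$ points of $X$ are points of $X^{(d)}$.
	Since $\per(X)$ is a power of $p$ dividing $[L : K]$, it divides $d$.
	Hence there is a point $z \in X^{(d)}(K)$.
	The set
		\[
			\{\psi \in \Psi \mid d \psi = [z]\}
		\]
	is a $C$-stable torsor under the finite $p$-group $\Phi[d]$.
	It has a $C$-fixed element $\psi$, since the order of $C$ is prime to $p$.
	Let $s \in X^{(d)}(K')$ be the sum of the images of $x$
	under the $d$ embeddings of $L$ over $K'$.
	All these images have class $[x]$.
	Hence
		\[
			d (\psi - [x]) = [z - s] \in \Phi_{K'}.
		\]
	By \eqref{Eq:Comp}, we can translate $x$ by a point of $A(L)$ so that $[x] = \psi$.
	Let $M$ be the Galois closure of $L / K$ and let $\Gamma = \Gal(M / K)$.
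	We now have
		\begin{equation}
			\label{Eq:Integral}
			\gamma x - x \in \cA(\Order_{M})
			\text{ for all } \gamma \in \Gamma,
			\qquad
			d x - z \in \cA(\Order_{M}).
		\end{equation}

	We construct a regular model of $X_{K'}$ with an action of $C$.
	Identify $X_{M}$ with $A_{M}$ by means of $x$.
	An element $\gamma \in \Gamma$ then acts
	by its natural semilinear action followed by translation by $\gamma x - x$.
	By \eqref{Eq:Integral}, this twisted action extends to $\cA_{\Order_{M}}$.
	Let $\cX$ be the quotient of $\cA_{\Order_{M}}$
	by the twisted action of $\Gal(M / K')$.
	It is a normal scheme, flat and of finite type over $\Order_{K'}$,
	with generic fiber $X_{K'}$ and a semilinear action of $C$.
	Translations by $\cA(\Order_{K'})$ commute with $\Gal(M / K')$,
	so they act on $\cX$ as well.

	Let $D$ be the reduced special fiber of $\cX$.
	It is irreducible, and $D(k) = \cA(k) / W$,
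	where $W$ is the finite subgroup formed by the reductions of the $\gamma x - x$
	for $\gamma \in \Gal(M / K')$.
	Since $\cA(\Order_{K'}) \to \cA(k)$ is surjective,
	the translations act transitively on $D(k)$.
	The regular locus of the excellent normal scheme $\cX$ is open
	and contains the generic point of $D$.
	The smooth locus of $D$ is also open and non-empty.
	By transitivity, $\cX$ is regular and $D$ is smooth.
	Let $\mu$ be the multiplicity of $D$ in the special fiber.
	Locally on $\cX$, a prime element of $K'$
	is a unit times the $\mu$-th power of an equation of $D$.
	The point $x$ extends to an $\Order_{M}$-point of $\cX$,
	hence to an $\Order_{L}$-point.
	Taking valuations in $L$, we see that $\mu$ divides $d$.

	We show that $C$ has a fixed point on $D(k)$.
	The obstruction lies in $H^{1}(C, \cA(k) / W)$
	and is represented by the reduction of $\gamma \mapsto \gamma x - x$.
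	We have
		\[
			d (\gamma x - x) = \gamma (d x - z) - (d x - z).
		\]
	By \eqref{Eq:Integral}, the obstruction is killed by $d$.
	It is also killed by the order of $C$, so it vanishes.

	Let $R$ be the local ring of $\cX$ at a fixed point and let $g = \dim A$.
	The group $C$ is cyclic of order prime to $p$ and acts $\Order_{K}$-linearly on $R$.
	Hence the maximal ideal of $R$ is the direct sum of its eigenspaces.
	Choose eigenvectors $t_{1}, \dots, t_{g}$ in it
	that restrict to a regular system of parameters on $D$.
	Together with an equation of $D$, they form a regular system of parameters of $R$.
	Thus $R / (t_{1}, \dots, t_{g})$ is a discrete valuation ring with residue field $k$,
	in which a prime element of $K'$ has valuation $\mu$.
	It is a local ring of a quasi-finite scheme over the complete ring $\Order_{K'}$,
	so it is finite free of rank $\mu$.
	Its fraction field defines a closed point of $X_{K'}$ of degree $\mu$.
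	This point is stable under $C$, because the ideal $(t_{1}, \dots, t_{g})$ is.
	By Galois descent, it comes from a closed point of $X$ of degree $\mu$.
	Since $\mu$ divides $d$, the proposition follows.
\end{proof}

\begin{Rmk}
	Theorem \ref{Thm:Local} (\ref{Ass:Tame}) does not extend to finite residue fields.
	Let $F$ be a local field whose residue field has order congruent to $2$ modulo $3$.
	The composite of the unramified cubic extension and $F(\mu_{3}, \pi^{1 / 3})$
	is a tame extension with Galois group $\Gamma_{3}$.
	Propositions \ref{Prop:Torus} and \ref{Prop:Small} give
	an abelian fourfold over $F$ that is semistable over this extension,
	and a torsor under it that has index $3$ and does not attain it.
\end{Rmk}


\end{document}
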